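\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{innerassumption}{Assumption}
\newenvironment{assumption}[1]
 {\renewcommand\theinnerassumption{#1}\innerassumption}{\endinnerassumption}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\brho}{\bar\rho}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bz}{\bm z}
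\newcommand{\ba}{\bm a}
\DeclareMathOperator{\dv}{div}

\title[Large deviations for the Bose gas]{From mean field games to the Bose gas: Large deviations of the ground state and the emptiness formation probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ground state of a Bose gas in the thermodynamic limit, in any dimension $d$, with a short range repulsive interaction of arbitrary strength. At every density with finite and nonzero compressibility, we prove that the particle density on a large scale $R$ satisfies a large deviation principle at speed $R^{d+1}$. The rate function is the least action of a compressible fluid in imaginary time. We deduce that a convex region of size $R$ is empty with probability $\exp(-(\mathfrak c+o(1))R^{d+1})$, and we identify $\mathfrak c$. This proves Abanov's hydrodynamic formula for the emptiness formation probability of these gases, including the Lieb--Liniger gas at every coupling and density. The proof treats the ground state as the equilibrium of an $N$-player game. In loose analogy with work of Delarue, Lacker and Ramanan, we compare the unknown equilibrium feedback with the feedbacks of auxiliary particle systems built from the limiting mean field game.
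\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\em Description of the Model.} Consider $N$ bosons on the torus $\T_L=(\R/L\mathbb Z)^d$, with Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}v(x_i-x_j),
\end{equation}
where $v\ge0$ has finite range and does not depend on $N$. Let $\Psi$ be the normalized ground state. The positions $\bx=(x_1,\dots,x_N)$ have law $\PP=\Psi^2\,d\bx$. We observe them on a scale $R$ through the empirical measure
\[
m^R_{\bx}=\frac1{R^d}\sum_i\delta_{x_i/R},
\]
where $\T_L$ is identified with $[-L/2,L/2)^d$. Limits are taken along an arbitrary sequence of triples $(N,L,R)$ with
\begin{equation}\label{eq:regime}
R\to\infty,\qquad L/R\to\infty,\qquad N/L^d\to\brho\in(0,\infty).
\end{equation}

The basic rare event is that a region $R\Omega$ contains no particle. Its probability is called the \emph{emptiness formation probability}. For one-dimensional quantum fluids, Abanov \cite{Ab}, building on \cite{AK}, predicted that it decays like $\exp(-\mathfrak cR^2)$, where $\mathfrak c$ is the action of a solution of the Euler equations in imaginary time. According to this prediction, the interaction enters only through the energy per unit volume $e(\rho)$ of the homogeneous gas. In dimension $d$ the same reasoning gives the exponent $d+1$. The formula has been worked out for the Lieb--Liniger gas and for polytropic fluids \cite{YK,YGK}. Its derivation postulates a hydrodynamic path integral, and the problem is to obtain it from \eqref{eq:H}.
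\vskip4pt

{\em Main Results and Strategy of Proof.} Let $F(\rho)=e(\rho)-e(\brho)-e'(\brho)(\rho-\brho)$, and set
\[
J(m)=2\inf\left\{\int_0^\infty\!\!\int_{\R^d}\Big(\frac{|j|^2}{4\rho}+F(\rho)\Big)dx\,dt\ :\ \partial_t\rho+\dv j=0,\ \rho_0=m\right\}.
\]
We prove the following.
\begin{enumerate}
\item The measures $m^R_{\bx}$ satisfy a large deviation principle (LDP) with speed $R^{d+1}$ and good rate function $J$ (Theorem \ref{th:LDP}).
\item For a bounded convex open set $\Omega$, the emptiness formation probability equals $\exp(-(\mathfrak c(\Omega)+o(1))R^{d+1})$, where $\mathfrak c(\Omega)=\min\{J(m):m(\Omega)=0\}$. Given that the region is empty, the density concentrates on the minimizers (Theorem \ref{th:EFP}).
\end{enumerate}

Our use of auxiliary systems loosely follows the work of Delarue, Lacker and Ramanan \cite{DLR} on large deviations for mean field games, which refines an estimate of \cite{CDLL}. They use the limiting game to construct an auxiliary particle system. They bound the mean square distance between its feedback and the equilibrium feedback by the error that it makes in the $N$-player equation. No estimate on the derivatives of the $N$-player solution that is uniform in $N$ is required, and the comparison is strong enough to transfer large deviations.

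Here $U=-\log\Psi$ is the value function of an $N$-player game with a common cost, and $J$ is given by a first order mean field game with local coupling. The comparison of feedbacks takes the form of the classical identity
\[
\int|\nabla\log\Phi-\nabla\log\Psi|^2\,\Phi^2=\langle\Phi,H\Phi\rangle-\langle\Psi,H\Psi\rangle
\]
for a normalized auxiliary state $\Phi$. There are two differences from \cite{DLR}. First, we have no classical solution of the master equation and no exponential equivalence. We use instead one auxiliary system for each half of the mean field game. The Hamilton--Jacobi equation gives tilted ground states, which yield the upper bound. The continuity equation gives a system of rigid cells, each in its own ground state and carried by the flow, which yields the lower bound. Second, $L$ may be arbitrarily large compared with $R$. Every error must therefore be measured against $R^d$ rather than $N$, and this calls for local surgery on the ground state.

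The leading asymptotics of the emptiness formation probability are known for gases whose ground state is an explicit random matrix ensemble, such as one-dimensional free fermions \cite{Wi} and the Calogero--Sutherland gas \cite{VV}. An action of the above type, with a cubic $e$, also governs the large deviations of Dyson's Brownian motion \cite{GZ}. For the XXZ spin system in dimension $d$, Crawford, Ng and Starr \cite{CNS} used reflection positivity to obtain upper and lower bounds of the form $\exp(-cR^{d+1})$, with constants that do not match. For the Bose gas in the mean field scaling, Rademacher \cite{Ra} proved large deviation bounds for one-particle observables that match to second order in the deviation. To our knowledge, the exact rate was not known for any of the gases treated here.

Several classical ideas enter the proof. The upper bound is an Agmon estimate \cite{Ag}, combined with the convex duality of \cite{BB,Ca}. The energy estimates use IMS localization \cite{CFKS} and the box method \cite{Ru,LSSY}. Lemma \ref{le:rearrange} uses displacement interpolation \cite{Mc}, and it plays the role of the patching arguments in variational principles for random surfaces \cite{CKP,Sh}.
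\vskip4pt

{\em Required assumptions and examples.} The interaction is either bounded or, in dimension one, a point interaction. We assume that the compressibility at $\brho$ is finite and nonzero. We do not assume that the gas is dilute, weakly coupled or condensed. The condition on $\brho$ holds at every density for the Lieb--Liniger gas, and at almost every chemical potential when $v$ is of class $C^2$.
\vskip4pt

{\em Organization of the Paper.} Section \ref{se:setup} introduces the two games and the assumptions, and Section \ref{se:results} states the results. Section \ref{se:estimates} contains the local energy estimates. The upper and lower bounds are proved in Sections \ref{se:upper} and \ref{se:lower}. Section \ref{se:examples} treats the examples, and Section \ref{se:conclusion} lists what remains open.

\section{Ground states and mean field games}\label{se:setup}

\subsection{Notation and model inputs}

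We write $\cN(A)=\cN_{\bx}(A)$ for the number of points of a configuration $\bx$ in a set $A$. With $Q=[0,1)^d$, we measure the crowding of a configuration by
\[
P(\bx)=\int\cN_{\bx}(z+Q)^2\,dz,
\]
and $P_A(\bx)$ denotes the value of $P$ on the points of $\bx$ that lie in $A$. Expanding the square gives the first bound below, and the Cauchy--Schwarz inequality gives the other two:
\begin{equation}\label{eq:P}
\begin{gathered}
P(\bx)\le\#\{(i,k):|x_i-x_k|\le\sqrt d\},\qquad \cN_{\bx}(A)^2\le|A-Q|\,P_A(\bx),\\
\#\{(i,k):|x_i-y_k|\le b\}\le C_b\big(P(\bx)+P(\by)\big).
\end{gathered}
\end{equation}

A \emph{state} is a real function $\Phi\in H^1$ of finitely many particles with $\|\Phi\|=1$, where $\|\cdot\|$ is the $L^2$ norm. States need not be symmetric. We write $\langle G\rangle_\Phi=\int G\,\Phi^2$ and
\[
\cH[\Phi]=\|\nabla\Phi\|^2+\sum_{i<k}\langle v(x_i-x_k)\rangle_\Phi .
\]
The Cauchy--Schwarz inequality also shows that, for the gradient in any group of variables,
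\begin{equation}\label{eq:convex}
\Phi=\Big(\int\Phi_\omega^2\,d\omega\Big)^{1/2}\quad\Longrightarrow\quad|\nabla\Phi|^2\le\int|\nabla\Phi_\omega|^2\,d\omega .
\end{equation}

Let $\cM$ be the Polish space of nonnegative Radon measures on $\R^d$ with the vague topology. We identify a density with the corresponding measure. The quadratic Wasserstein distance between finite measures of equal mass is denoted by $\W_2$. Constants $c,C>0$ do not depend on $(N,L,R)$.

\subsection{The ground state and the $N$-player game}

The interaction is specified in Assumption \ref{as:A} below. It vanishes for $|x|>r_0$, and $\|v\|_1$ denotes its total mass.

Let $E_L(N)$ be the minimum of $\cH$ over states on $\T_L^N$. The minimizer $\Psi$ is unique up to sign, and it may be taken strictly positive. It is therefore symmetric and translation invariant. It is also Lipschitz. These are standard facts of elliptic theory; for a point interaction, one first factors out the cusps on the diagonals.

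The function $U=-\log\Psi$ solves
\[
E_L(N)-\Delta U+|\nabla U|^2=\sum_{i<k}v(x_i-x_k).
\]
This is the ergodic Bellman equation of $N$ players with dynamics $dX^i=\alpha^idt+\sqrt2\,dB^i$ and common running cost $\frac14\sum_i|\alpha^i|^2+\sum_{i<k}v(X^i-X^k)$; see \cite{Ho}. The optimal feedback is $-2\nabla U$, and its invariant law is $\PP$. Testing the eigenvalue equation against $\Phi^2/\Psi$ for Lipschitz $\Phi$, and extending by density, gives for every state on $\T_L^N$
\begin{equation}\label{eq:key}
\cE[\Phi]:=\cH[\Phi]-E_L(N)=\|\nabla\Phi+\Phi\nabla U\|^2 .
\end{equation}
We call $\cE[\Phi]$ the \emph{excess energy}. Since $v\ge0$, and since a particle can be added in the constant state,
\begin{equation}\label{eq:add}
0\le E_L(k+1)-E_L(k)\le\|v\|_1\,k/L^d .
\end{equation}

Let $D_r(n)$ be the minimum of $\cH$ over $n$-particle states with Dirichlet conditions in a cube of side $r$. The classical subadditivity argument \cite[Section 3.5]{Ru}, which applies without change to a point interaction, gives a convex function $e$ on $[0,\infty)$ with $0\le e(\rho)\le\frac12\|v\|_1\rho^2$ and
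\begin{equation}\label{eq:thermo}
r^{-d}D_r(n)\to e(\rho)\qquad\text{whenever } r\to\infty\text{ and } n/r^d\to\rho .
\end{equation}
Filling a large cube with copies of a given one, separated by gaps of width $r_0$, shows that for all $n$ and $r$
\begin{equation}\label{eq:tiling}
D_r(n)\ge\hat r^d\,e(n/\hat r^d),\qquad \hat r:=r+r_0 .
\end{equation}

\subsection{The mean field game}

With $\mu=e'(\brho)$, let
\[
F(\rho)=e(\rho)-e(\brho)-\mu(\rho-\brho),\qquad F^*(w)=\sup_{\rho\ge0}\big(w\rho-F(\rho)\big).
\]
The symbol $\iint$ denotes integration over $[0,\infty)\times\R^d$, and $\cT=C_c^\infty([0,\infty)\times\R^d)$. For locally integrable $\rho\ge0$ and $j$, define the action
\[
\cA(\rho,j)=\iint\Big(\frac{|j|^2}{4\rho}+F(\rho)\Big),
\]
where $|j|^2/0$ is $0$ if $j=0$ and $\infty$ otherwise. We call $(\rho,j)$ a \emph{path starting from} $m\in\cM$ if
\begin{equation}\label{eq:continuity}
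\int\theta(0,\cdot)\,dm=-\iint(\rho\,\partial_t\theta+j\cdot\nabla\theta)\qquad\text{for all }\theta\in\cT .
\end{equation}
The rate function $J(m)$ is the infimum of $2\cA$ over these paths. The formal optimality conditions are the first order mean field game system of Lasry and Lions \cite{LaLi},
\begin{equation}\label{eq:MFG}
-\partial_t\theta+|\nabla\theta|^2=F'(\rho),\qquad\partial_t\rho-2\dv(\rho\nabla\theta)=0 .
\end{equation}
These are also the Euler equations in imaginary time. We will need no regularity theory for them.

\subsection{Assumptions}

\begin{assumption}{A}\label{as:A}
One of the following holds.
\begin{enumerate}
\item The function $v:\R^d\to[0,\infty)$ is even, bounded, measurable and compactly supported, and it is bounded below by a positive constant near the origin.
\item $d=1$ and $v=\gamma\delta_0$ with $0<\gamma<\infty$.
\end{enumerate}
\end{assumption}

\begin{assumption}{B}\label{as:B}
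The function $e$ is differentiable at $\brho$, and there are $c,C>0$ such that, for $\rho$ near $\brho$,
\begin{equation}\label{eq:quad}
c(\rho-\brho)^2\le F(\rho)\le C(\rho-\brho)^2 .
\end{equation}
\end{assumption}

Assumption \ref{as:B} holds if $e''(\brho)$ exists and is positive. It says that the speed of sound is finite and nonzero, as the hydrodynamic prediction presupposes. Both assumptions are in force in Sections \ref{se:results}--\ref{se:lower}.

\section{Statements of main results}\label{se:results}

\subsection{Large deviations}

\begin{theorem}\label{th:LDP}
Suppose Assumptions \ref{as:A} and \ref{as:B} hold. The function $J$ is convex, has compact level sets in $\cM$, and vanishes only at the constant density $\brho$. Along any sequence satisfying \eqref{eq:regime}, for all open $O\subset\cM$ and closed $S\subset\cM$,
\[
\liminf\frac1{R^{d+1}}\log\PP(m^R_{\bx}\in O)\ge-\inf_OJ,\qquad
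\limsup\frac1{R^{d+1}}\log\PP(m^R_{\bx}\in S)\le-\inf_SJ .
\]
\end{theorem}

\subsection{Emptiness formation}

The set of measures that vanish on $\Omega$ has empty interior. The lower bound in the next result is therefore not a formal consequence of the LDP.

\begin{theorem}\label{th:EFP}
Suppose Assumptions \ref{as:A} and \ref{as:B} hold, and let $\Omega\subset\R^d$ be nonempty, bounded, open and convex. Along any sequence satisfying \eqref{eq:regime},
\[
\lim\frac1{R^{d+1}}\log\PP\big(\cN(R\Omega)=0\big)=-\mathfrak c(\Omega),\qquad
\mathfrak c(\Omega):=\min_{m(\Omega)=0}J(m)\in(0,\infty).
\]
Conditionally on $\cN(R\Omega)=0$, the measure $m^R_{\bx}$ lies in any given neighborhood of the set of minimizers with probability tending to one. If $e$ is strictly convex, the minimizer is unique.
\end{theorem}

Both theorems are proved in Section \ref{se:end}. They cover the customary order of limits, in which the volume becomes infinite first.

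\begin{corollary}
In the setting of Theorem \ref{th:EFP}, let $p(R)$ be any limit point of $\PP(\cN(R\Omega)=0)$ as $L\to\infty$ and $N/L^d\to\brho$ with $R$ fixed. Then $R^{-d-1}\log p(R)\to-\mathfrak c(\Omega)$ as $R\to\infty$.
\end{corollary}

\begin{proof}
Otherwise a diagonal argument would give a sequence that satisfies \eqref{eq:regime} and violates Theorem \ref{th:EFP}.
\end{proof}

\section{Main estimates}\label{se:estimates}

This section bounds the excess energy from below for arbitrary states (Proposition \ref{pr:LDA}). It also constructs states with small excess energy in which a cube is cut off from its exterior (Proposition \ref{pr:cut}).

\subsection{Superstability and localization}

\begin{lemma}\label{le:super}
Under Assumption \ref{as:A}, every $n$-particle state satisfies $\cH[\Phi]\ge c\langle P\rangle_\Phi-Cn$.
\end{lemma}

\begin{proof}
We claim that $k$ particles in a unit cube with Neumann conditions have energy at least $ck^2-Ck$. Apply this to the particles in $z+Q$ and integrate over $z$. Each kinetic term is counted once and each pair at most once, so the lemma follows.

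In case \ref{as:A}(1), divide the cube into a fixed number of small cubes within which $v\ge c$. The claim then follows from the Cauchy--Schwarz inequality. In case \ref{as:A}(2), two particles in a unit interval have positive Neumann energy. By scaling, their energy in an interval of length $h\le1$ is at least $c/h$. For $k\ge2$, divide the unit interval into $\lfloor k/2\rfloor$ equal parts. However the particles are assigned to the parts, one can form at least $k/4$ disjoint pairs, each within one part. The energy is thus at least $ck^2$.
\end{proof}

By \eqref{eq:P} and Lemma \ref{le:super}, $e(\rho)\ge c\rho^2-C\rho$. Together with convexity, this extends \eqref{eq:quad} to all $\rho\ge0$. In particular $F^*$ is finite and continuous, and $F^*(0)=0$.

Let $\Lambda_1,\dots,\Lambda_M\subset\T_L$ be disjoint open cubes of side $r$, where $r\le L/2$ is large. Set
\[
\alpha_a=\tfrac\pi2\min\big(1,\operatorname{dist}(\cdot,\Lambda_a^c)/\sqrt r\big),\qquad\chi_a=\sin\alpha_a,\qquad\chi_0=\cos\Big(\sum_a\alpha_a\Big).
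\]
Then $\sum_{a=0}^M\chi_a^2=1$, and $\sum_{a=0}^M|\nabla\chi_a|^2\le\frac3r\bm1_{\bigcup\Lambda_a}$. The \emph{core} of $\Lambda_a$ is the concentric cube of side $r-2\sqrt r$, on which $\chi_a=1$. Its \emph{inner cube} is the concentric open cube of side $r'=r-2\sqrt r-2r_0$.

Given a state $\Phi$ on $\T_L^N$, sample $\bx$ from $\Phi^2$, and independently give particle $i$ the label $a$ with probability $\chi_a^2(x_i)$. Let $\E$ denote the joint expectation and $n_a$ the number of particles with label $a$. For a vector of labels $\ba$, write
\[
\Phi\prod_i\chi_{a_i}(x_i)=\sqrt{p_{\ba}}\,\Phi_{\ba},\qquad\|\Phi_{\ba}\|=1 .
\]
Thus $p_{\ba}$ is the probability of $\ba$, and $\Phi_{\ba}^2$ is the conditional density of $\bx$. Expanding the gradients gives the IMS inequality
\begin{equation}\label{eq:IMS}
\E\,\cH[\Phi_{\ba}]\le\cH[\Phi]+\frac3r\Big\langle\cN\Big(\bigcup_a\Lambda_a\Big)\Big\rangle_\Phi .
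\end{equation}
Let $\Xi_{\ba}$ be the square root of the marginal density of the particles with label $0$ under $\Phi_{\ba}^2$. Dropping the interactions between different labels and using \eqref{eq:convex}, we get
\begin{equation}\label{eq:split}
\cH[\Phi_{\ba}]\ge\sum_{a=1}^MD_r(n_a)+\cH[\Xi_{\ba}].
\end{equation}
Particles with label $0$ avoid the cores, so they do not interact with particles in the inner cubes. Placing the Dirichlet ground state of $k$ particles in each inner cube gives
\begin{equation}\label{eq:refill}
E_L(n_0+Mk)\le\cH[\Xi_{\ba}]+MD_{r'}(k).
\end{equation}

\begin{lemma}\label{le:density}
For every cube $\Lambda$ whose side $r\le L/4$ is large enough, and every state $\Phi$ on $\T_L^N$,
\[
\langle P_\Lambda\rangle_\Phi\le C\big(r^d+\cE[\Phi]\big).
\]
\end{lemma}

\begin{proof}
Let $A<\infty$ be the supremum of the left side over all translates of $\Lambda$. Localize with the single concentric cube $\Lambda_1$ of side $2r$. Its core contains $\Lambda$, so all particles in $\Lambda$ have label $1$. Apply Lemma \ref{le:super} to the particles with label $1$. By \eqref{eq:add}, the others have energy at least $E_L(N-n_1)\ge E_L(N)-Cn_1$. Then \eqref{eq:IMS} and \eqref{eq:P} give
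\[
c\langle P_\Lambda\rangle_\Phi\le\cE[\Phi]+C\langle\cN(\Lambda_1)\rangle_\Phi\le\cE[\Phi]+C\sqrt{r^dA}.
\]
Take the supremum over translates and solve for $A$.
\end{proof}

\subsection{Cutting the ground state}

\begin{lemma}\label{le:LLN}
For every fixed cube $\Lambda\subset\R^d$, we have $\big\langle\big|m^R_{\bx}(\Lambda)-\brho|\Lambda|\big|\big\rangle_\Psi\to0$.
\end{lemma}

\begin{proof}
Let $r$ be the side of $R\Lambda$. Localize $\Psi$ with $M=\lfloor L/r\rfloor^d$ disjoint translates of $\Lambda_1=R\Lambda$. By translation invariance, $n_1,\dots,n_M$ have the same law, and the nonnegative variable $\cN(\Lambda_1)-n_1$ has mean $o(r^d)$. Hence $\E n_1/\hat r^d\to\brho$. By \eqref{eq:tiling}, \eqref{eq:IMS} and \eqref{eq:split},
\begin{equation}\label{eq:periodic}
M\hat r^d\,\E\,e(n_1/\hat r^d)-\frac{3N}r\le E_L(N)\le D_{L-r_0}(N)=L^d\big(e(\brho)+o(1)\big).
\end{equation}
Since $M\hat r^d/L^d\to1$, it follows that $\E F(n_1/\hat r^d)\to0$. Now use \eqref{eq:quad}.
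\end{proof}

\begin{proposition}\label{pr:cut}
Fix a cube $\Lambda\subset\R^d$, and localize $\Psi$ with the single cube $R\Lambda$. One can choose integers $n$ with the following properties. Let $\Psi^\circ=\Psi_{\ba}$ and $\Xi=\Xi_{\ba}$, where $\ba$ gives label $1$ to the first $n$ particles and label $0$ to the others.
\begin{enumerate}[(i)]
\item The event $\{n_1=n\}$ has probability at least $cR^{-d}$, and $n/R^d\to\brho|\Lambda|$.
\item Under $(\Psi^\circ)^2$, the measure $R^{-d}\sum_{i\le n}\delta_{x_i/R}$ converges in probability to $\brho\bm1_\Lambda$.
\item $\cE[\Psi^\circ]=o(R^d)$.
\item $\cH[\Xi]\le E_L(N)-R^d|\Lambda|e(\brho)+o(R^d)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta$ be the bounded Lipschitz distance between $\brho\bm1_\Lambda$ and the empirical measure, on scale $R$, of the particles with label $1$. The mean number of particles in $R\Lambda$ with label $0$ is $o(R^d)$. Lemma \ref{le:LLN}, applied to the cubes of a fine partition of $\Lambda$, therefore gives $\E\beta\to0$. By \eqref{eq:IMS},
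\[
\varepsilon:=\E\big[\beta+R^{-d}\cE[\Psi_{\ba}]\big]\to0 .
\]
Call $n$ good if the conditional expectation of this nonnegative variable given $n_1=n$ is at most $2\varepsilon$. The good values have total probability at least $1/2$. Each satisfies $|n/R^d-\brho|\Lambda||\le2\varepsilon$, so there are $O(R^d)$ of them. Take the most likely one, which gives (i). By symmetry, all label vectors with $n_1=n$ give the same conditional expectation, which proves (ii) and (iii). Finally, (iv) follows from (iii), \eqref{eq:split} and \eqref{eq:thermo}.
\end{proof}

The next lemma shows that the rest of the torus acts as a reservoir at chemical potential $\mu$.

\begin{lemma}\label{le:chemical}
For every $b>0$, uniformly over integers $|q|\le bR^d$,
\[
E_L(N+q)-E_L(N)=\mu q+o(R^d).
\]
\end{lemma}

\begin{proof}
It suffices to consider an arbitrary sequence of such $q$. Apply Proposition \ref{pr:cut} to a cube with $\brho|\Lambda|>b$, and put $n+q$ particles in the inner cube. With $r^d=R^d|\Lambda|$, the bounds \eqref{eq:refill}, (iv), \eqref{eq:thermo} and \eqref{eq:quad} give
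\[
E_L(N+q)-E_L(N)\le r^d\big[e(\brho+q/r^d)-e(\brho)\big]+o(R^d)\le\mu q+\frac{Cb^2}{|\Lambda|}R^d+o(R^d).
\]
Letting $|\Lambda|\to\infty$ proves one inequality. The sequence $(N+q,L,R)$ also satisfies \eqref{eq:regime}. Applying the inequality to it, with $-q$ in place of $q$, proves the other.
\end{proof}

\subsection{A local lower bound on the excess energy}

\begin{proposition}\label{pr:LDA}
For $w\in C_c(\R^d)$, let
\[
S_R(w)=R^{-d}\sup_\Phi\Big\{\Big\langle\sum_iw(x_i/R)\Big\rangle_\Phi-\cE[\Phi]\Big\}.
\]
Then $\limsup S_R(w)\le\int F^*(w(x))\,dx$. Moreover, for large $R$, the quantity $S_R(w)$ is bounded by a constant that depends only on $\|w\|_\infty$ and on a cube $\Lambda$ containing the support of $w$.
\end{proposition}

\begin{proof}
By \eqref{eq:P} and Lemma \ref{le:density}, $\langle\cN(R\Lambda)^2\rangle_\Phi\le CR^d(R^d+\cE[\Phi])$. This proves the last assertion. Comparing with $\Phi=\Psi$, it also shows that the supremum may be restricted to states with $\cE[\Phi]\le CR^d$. These satisfy
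\begin{equation}\label{eq:moments}
\langle P_{R\Lambda}\rangle_\Phi\le CR^d,\qquad\langle\cN(R\Lambda)^2\rangle_\Phi\le CR^{2d},
\end{equation}
and all errors below are uniform over such states.

Divide $\Lambda$ into $M$ cubes of side $\delta$, and let $w_a$ be the values of $w$ at their centers. Localize $\Phi$ with the dilated cubes, of side $r=\delta R$. Put $k=\lfloor\brho r^d\rfloor$ and $q=Mk-\sum_{a\ge1}n_a$. By \eqref{eq:IMS}--\eqref{eq:refill},
\[
\cE[\Phi]\ge\sum_{a=1}^M\big(\E D_r(n_a)-D_{r'}(k)\big)+\E\big[E_L(N+q)-E_L(N)\big]-o(R^d).
\]
On $\{|q|\le bR^d\}$ we use Lemma \ref{le:chemical}. On the complement we use $E_L(N+q)-E_L(N)\ge-C|q|$, which follows from \eqref{eq:add}. By \eqref{eq:moments}, $\E[|q|;|q|>bR^d]\le CR^d/b$. Since $b$ is arbitrary, the last expectation in the display is at least $\mu\E q-o(R^d)$. Then \eqref{eq:thermo} and \eqref{eq:tiling} yield
\[
\cE[\Phi]\ge\sum_{a=1}^M\hat r^d\,\E F(n_a/\hat r^d)-o(R^d)\ge\sum_{a=1}^M\big(w_a\E n_a-\hat r^dF^*(w_a)\big)-o(R^d).
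\]
The part $A$ of $R\Lambda$ outside the cores satisfies $|A-Q|=o(R^d)$. By \eqref{eq:P} and \eqref{eq:moments}, it contains $o(R^d)$ particles on average. Hence
\[
\Big\langle\sum_iw(x_i/R)\Big\rangle_\Phi\le\sum_{a=1}^Mw_a\E n_a+C\omega(\delta)R^d+o(R^d),
\]
where $\omega(\delta)$ is the largest oscillation of $w$ on a cube of side $\delta$. Subtract the two bounds, and let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Proof of the upper bound}\label{se:upper}

\subsection{Tilted ground states}

The first auxiliary system is built from the Hamilton--Jacobi equation in \eqref{eq:MFG}. For $\theta\in\cT$, set
\[
\mathcal B(\theta)=\iint F^*\big(-\partial_t\theta+|\nabla\theta|^2\big).
\]

\begin{proposition}\label{pr:mgf}
For every $\theta\in\cT$,
\[
\limsup\frac1{R^{d+1}}\log\Big\langle\exp\Big(2R^{d+1}\int\theta(0,\cdot)\,dm^R_{\bx}\Big)\Big\rangle_\Psi\le2\mathcal B(\theta).
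\]
\end{proposition}

\begin{proof}
Let $\Theta_t(\bx)=R\sum_i\theta(t,x_i/R)$, and set $Z_t=\|e^{\Theta_t}\Psi\|^2$ and $\Phi_t=Z_t^{-1/2}e^{\Theta_t}\Psi$. We must estimate $Z_0$, and $Z_t=1$ for large $t$. By \eqref{eq:key},
\[
\cE[\Phi_t]=\langle|\nabla\Theta_t|^2\rangle_{\Phi_t}=\Big\langle\sum_i|\nabla\theta|^2(t,x_i/R)\Big\rangle_{\Phi_t}.
\]
With $w_t=(-\partial_t\theta+|\nabla\theta|^2)(t,\cdot)$, it follows that
\[
-\frac1{2R}\frac d{dt}\log Z_t=\Big\langle\sum_iw_t(x_i/R)\Big\rangle_{\Phi_t}-\cE[\Phi_t]\le R^dS_R(w_t).
\]
Integrate over a bounded time interval that carries $\theta$. Proposition \ref{pr:LDA} and the reverse Fatou lemma complete the proof.
\end{proof}

\subsection{The dual form of the rate function}

\begin{lemma}\label{le:dual}
For $m\in\cM$,
\[
J(m)=2\sup_{\theta\in\cT}\Big\{\int\theta(0,\cdot)\,dm-\mathcal B(\theta)\Big\}.
\]
If $J(m)<\infty$, the infimum that defines it is attained.
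\end{lemma}

\begin{proof}
On a level set of $\cA$, the functions $\rho-\brho$ and $j/\sqrt\rho$ are bounded in $L^2$, by \eqref{eq:quad}. Hence $j$ is bounded in $L^{4/3}_{\rm loc}$. The integrand of $\cA$ is convex, nonnegative and lower semicontinuous, so the level sets are weakly compact in $L^2_{\rm loc}\times L^{4/3}_{\rm loc}$.

Give the space of linear forms on $\cT$ the topology of pointwise convergence. Let $\ell_{\rho,j}$ be the form on the right side of \eqref{eq:continuity}, and define $V(\ell)=\inf\{\cA(\rho,j):\ell_{\rho,j}=\ell\}$. The map $(\rho,j)\mapsto\ell_{\rho,j}$ is linear and weakly continuous. Thus the infimum is attained when it is finite, and $V$ is convex, proper and lower semicontinuous. Maximizing pointwise, first in $j$ and then in $\rho$, gives
\[
V^*(\theta)=\sup_{\rho,j}\iint\Big(-\rho\,\partial_t\theta-j\cdot\nabla\theta-\frac{|j|^2}{4\rho}-F(\rho)\Big)=\mathcal B(\theta).
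\]
The pointwise maximization is legitimate because the smallest maximizing $\rho$ is measurable, bounded, and equal to $\brho$ off the support of $\theta$. The formula now follows from the Fenchel--Moreau theorem $V=V^{**}$.
\end{proof}

In particular, $J$ is convex and lower semicontinuous. If $J(m)=0$, then $(\brho,0)$ is a path starting from $m$, so $m=\brho$.

\begin{proposition}\label{pr:upper}
The laws of $m^R_{\bx}$ are exponentially tight at speed $R^{d+1}$, and the upper bound of Theorem \ref{th:LDP} holds.
\end{proposition}

\begin{proof}
Let $b<J(m)$. By Lemma \ref{le:dual}, there is $\theta$ such that $m$ belongs to the open set
\[
\Big\{m':2\int\theta(0,\cdot)\,dm'-2\mathcal B(\theta)>b\Big\}.
\]
By Proposition \ref{pr:mgf} and Markov's inequality, this set has probability at most $\exp(-R^{d+1}(b-o(1)))$. A finite covering gives the upper bound for compact sets.

Let $B_k$ be the open ball of radius $k$, and apply Proposition \ref{pr:mgf} with $\theta(0,\cdot)\ge\bm1_{B_k}$. For each $b>0$ we find $A_k$ such that
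\[
\PP\big(m^R_{\bx}(B_k)>A_k\big)\le2^{-k}e^{-bR^{d+1}}
\]
for all but finitely many terms of the sequence. Increasing $A_k$ takes care of the remaining terms. The set $\{m:m(B_k)\le A_k\text{ for all }k\}$ is compact. This proves exponential tightness, which extends the upper bound to closed sets.
\end{proof}

\section{Proof of the lower bound}\label{se:lower}

\subsection{Reduction to compact paths}

Call a path of finite action \emph{compact} if $\rho$ is continuous on $[0,\infty)\times\R^d$ and $(\rho,j)=(\brho,0)$ outside a compact subset of $[0,\infty)\times\R^d$. Such a path satisfies $\int(\rho_t-\brho)\,dx=0$ for all $t$.

\begin{lemma}\label{le:compact}
Let $J(m)<\infty$, let $\zeta$ be a smooth compactly supported probability density, let $B$ be a ball, and let $\varepsilon>0$. There is a compact path with $\rho_0=m*\zeta$ on $B$ and $2\cA(\rho,j)\le J(m)+\varepsilon$.
\end{lemma}

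\begin{proof}
Take an optimal path starting from $m$, and set $\sigma=\rho-\brho\in L^2$. Since $j/\sqrt\rho\in L^2$ and $\sqrt\rho\le\sqrt{\brho}+|\sigma|^{1/2}$, we have $j\in L^2+L^{4/3}$.

Convolve the path in space with $\zeta$, and keep the same notation. By Jensen's inequality the action does not increase. Now, for every $k$,
\[
\sigma\in L^2_tH^k_x,\qquad j,\ \partial_t\sigma\in L^2_tH^k_x+L^{4/3}_tH^k_x .
\]
Hence $t\mapsto\sigma_t$ is continuous in $H^k$ and tends to $0$ as $t\to\infty$. In particular $\sigma$ is continuous and vanishes at infinity in $[0,\infty)\times\R^d$. As $\rho$ is now bounded, $j\in L^2$. Choose a compact set $S\supset\{0\}\times B$ outside of which $\rho\ge\brho/2$. Choose also $\beta\in\cT$ equal to $1$ near $S$.

For $T>0$, define the vector fields
\[
G(t,x)=\bm1_{t\le T}\int_t^Tj(s,x)\,ds,\qquad A(x)=\Big(\int_0^{x_1}\sigma_T(s,x_2,\dots,x_d)\,ds,\ 0,\dots,0\Big).
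\]
Then $G\in L^2\cap L^\infty$, $\dv G=\bm1_{t\le T}(\sigma-\sigma_T)$, and $\dv A=\sigma_T$. Let $\psi_b(x)=\psi(x/b)$, where $\psi\in C_c^\infty(\R^d)$ equals $1$ near $0$, and set
\begin{align*}
\tilde\sigma&=\dv(\psi_bG+\beta A)=\bm1_{t\le T}\psi_b(\sigma-\sigma_T)+\nabla\psi_b\cdot G+\beta\sigma_T+\nabla\beta\cdot A,\\
\tilde\jmath&=-\partial_t(\psi_bG+\beta A)=\bm1_{t\le T}\psi_bj-A\,\partial_t\beta .
\end{align*}
This pair has compact support and solves the continuity equation, and $\tilde\sigma$ is continuous. For large $T$ and $b$, it equals $(\sigma,j)$ on $S$.

Since $\sigma\in L^2$, there is a sequence $T\to\infty$ along which $T\|\sigma_T\|^2\to0$. Also $\|\sigma_T\|_\infty\to0$, so $A\to0$ uniformly on the support of $\beta$. Letting first $b\to\infty$ and then $T\to\infty$ along this sequence, we get $\tilde\sigma\to\sigma$ in $L^2\cap L^\infty$ and $\tilde\jmath\to j$ in $L^2$. Eventually $\brho+\tilde\sigma\ge\brho/4$ outside $S$, so $(\brho+\tilde\sigma,\tilde\jmath)$ is a compact path. This lower bound, the convergences and \eqref{eq:quad} show that its action tends to $\cA(\rho,j)$.
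\end{proof}

\subsection{The cost of a rearrangement}

Fix a cube $\Lambda$ centered at the origin, and take $n$, $\Psi^\circ$ and $\Xi$ from Proposition \ref{pr:cut}. In this subsection and in the proof of Proposition \ref{pr:lower}, we write a configuration as $(\bx,\by)$, where $\bx$ consists of the first $n$ particles. If $\phi$ is an $n$-particle state supported in the inner cube of $R\Lambda$, then Proposition \ref{pr:cut}(iv) gives
\begin{equation}\label{eq:inside}
\cE[\phi\otimes\Xi]\le\cH[\phi]-R^d|\Lambda|e(\brho)+o(R^d).
\end{equation}

Call a sequence of states $\Phi$ on $\T_L^N$ \emph{admissible}, with \emph{profile} $\nu$ and \emph{bound} $K$, if the following hold:
\begin{enumerate}[(a)]
\item the $\by$-marginal of $\Phi^2$ is $\Xi^2$;
\item under $\Phi^2$, the points of $\bx$ lie in $R\Lambda$, and $m^R_{\bx}\to\nu$ in probability;
\item $\cE[\Phi]\le KR^d$ for large $R$.
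\end{enumerate}
For example, $\Psi^\circ$ is admissible with profile $\brho\bm1_\Lambda$.

Fix a smooth $\kappa\ge0$ supported in the unit ball with $\int\kappa^2=1$, and write $\kappa_{\bz}(\bx)=\prod_{i\le n}\kappa(x_i-z_i)$. If $\xi$ has density $\kappa^2$, then in both cases of Assumption \ref{as:A},
\begin{equation}\label{eq:smear}
\E\,v(x+s\xi)\le Cs^{-1}\bm1_{|x|\le r_0+1},\qquad 0<s\le1 .
\end{equation}

The next lemma says that, at order $R^{d+1}$, the value function $U$ sees only the profile of a state and not its microscopic correlations.

\begin{lemma}\label{le:rearrange}
If $\Phi$ and $\Phi'$ are admissible with profiles $\nu$ and $\nu'$ and bound $K$, then
\[
\limsup R^{-d-1}\big|\langle U\rangle_\Phi-\langle U\rangle_{\Phi'}\big|\le C_{K,\Lambda}\,\W_2(\nu,\nu').
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A bound on the feedback.} By \eqref{eq:add}, every state $\Upsilon$ on $\T_L^N$ satisfies
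\[
\|\nabla_{\bx}\Upsilon\|^2\le\cH[\Upsilon]-E_L(N-n)\le\cE[\Upsilon]+Cn .
\]
Together with \eqref{eq:key}, this gives
\begin{equation}\label{eq:feedback}
\|\nabla_{\bx}\Upsilon\|^2+\langle|\nabla_{\bx}U|^2\rangle_\Upsilon\le C\big(\cE[\Upsilon]+R^d\big).
\end{equation}

\emph{Step 2: An interpolation.} Let $(\bm X,\bm Y)$ have density $\Phi^2$. By Lemma \ref{le:density},
\[
\E P(\bm X)+\E P_{2R\Lambda}(\bm Y)\le CR^d .
\]
The same bound holds for $\Phi'$. By Markov's inequality, there are therefore deterministic configurations $\bz\in(R\Lambda)^n$ with $P(\bz)\le CR^d$ and $m^R_{\bz}\to\nu'$. We will prove that
\begin{equation}\label{eq:hub}
\limsup R^{-d-1}\big|\langle U\rangle_\Phi-\langle U\rangle_{\kappa_{\bz}\otimes\Xi}\big|\le C\,\W_2(\nu,\nu').
\end{equation}
The same statement with $\Phi'$ in place of $\Phi$ has right side $0$, and the lemma follows.

Let $\bm Z$ be a permutation of $\bz$ that minimizes $\sum_i|X_i-Z_i|^2$, chosen as a measurable function of $\bm X$. Let $\bm\xi=(\xi_1,\dots,\xi_n)$ be i.i.d.\ with density $\kappa^2$ and independent of $(\bm X,\bm Y)$. Set
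\[
\bm X_s=\begin{cases}\bm X+s\bm\xi,&0\le s\le1,\\ \bm V_{s-1}+\bm\xi,&1\le s\le2,\end{cases}
\qquad\text{where }\bm V_t=(1-t)\bm X+t\bm Z .
\]
Optimality of the matching gives $(X_i-X_k)\cdot(Z_i-Z_k)\ge0$. Hence
\[
|V_{t,i}-V_{t,k}|\ge\max\big((1-t)|X_i-X_k|,\ t|Z_i-Z_k|\big).
\]
One of $t$ and $1-t$ is at least $1/2$, so \eqref{eq:P} yields $P(\bm V_t)\le C(P(\bm X)+P(\bz))$.

\emph{Step 3: Energy along the interpolation.} For $0<s\le2$, let $\Phi_s$ be the square root of the density of $(\bm X_s,\bm Y)$. This density is obtained from $\Phi^2$ by a Markov kernel that acts on $\bx$ and does not depend on $\by$. By \eqref{eq:convex}, $\|\nabla_{\by}\Phi_s\|\le\|\nabla_{\by}\Phi\|$. The interaction among the $\by$ particles is unchanged. These two parts of $\cH[\Phi_s]$ therefore add up to at most $\cH[\Phi]$.

For $s\le1$, the density $\Phi_s^2$ is a mixture of translates of $\Phi^2$, so $\|\nabla_{\bx}\Phi_s\|^2\le\|\nabla_{\bx}\Phi\|^2\le CR^d$ by \eqref{eq:convex} and \eqref{eq:feedback}. For $s\ge1$, \eqref{eq:convex} gives $\|\nabla_{\bx}\Phi_s\|^2\le n\|\nabla\kappa\|^2$. By \eqref{eq:smear}, \eqref{eq:P} and Step 2, the interactions that involve an $\bx$ particle contribute at most $CR^d/s$. Altogether, $\cE[\Phi_s]\le CR^d/s$.

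\emph{Step 4: Conclusion.} Since $U$ is symmetric, $\E U(\bm X_2,\bm Y)=\langle U\rangle_{\kappa_{\bz}\otimes\Xi}$. The function $U$ is Lipschitz and each $(\bm X_s,\bm Y)$ has a density, so the chain rule applies along the interpolation. By \eqref{eq:feedback} and Step 3,
\begin{align*}
\big|\langle U\rangle_\Phi-\langle U\rangle_{\kappa_{\bz}\otimes\Xi}\big|
&\le\int_0^2\langle|\nabla_{\bx}U|^2\rangle_{\Phi_s}^{1/2}\big(\E|\partial_s\bm X_s|^2\big)^{1/2}ds\\
&\le CR^d+CR^{d/2}\big(\E|\bm X-\bm Z|^2\big)^{1/2}.
\end{align*}
Finally, $R^{-d-2}|\bm X-\bm Z|^2=\W_2^2(m^R_{\bm X},m^R_{\bz})$. This variable is bounded and converges in probability to $\W_2^2(\nu,\nu')$, which proves \eqref{eq:hub}.
\end{proof}

\subsection{The system of moving cells}

The second auxiliary system is built from the continuity equation in \eqref{eq:MFG}.

\begin{proposition}\label{pr:lower}
Let $(\rho,j)$ be a compact path, let $O\subset\cM$ be an open neighborhood of $\rho_0$, and let $\Gamma\subset\R^d$ be a compact set, possibly empty, that is disjoint from the support of $\rho_0$. Then
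\[
\liminf R^{-d-1}\log\PP\big(m^R_{\bx}\in O,\ \cN(R\Gamma)=0\big)\ge-2\cA(\rho,j).
\]
\end{proposition}

\begin{proof}
We may assume that $O$ is defined by finitely many compactly supported test functions. Choose $T$ and an open cube $\Lambda$ centered at the origin such that $(\rho,j)=(\brho,0)$ outside a compact subset of $[0,T)\times\Lambda$. Take $\Lambda$ large enough to contain $\Gamma$ and the supports of the test functions. In this proof, densities are restricted to $\Lambda$. Each $\rho_t$ then has mass $\brho|\Lambda|$.

\emph{Step 1: From the probability to the value function.} Choose $\bz$ with $n$ points in $R\operatorname{supp}\rho_0$ whose unit neighborhoods lie in the inner cube of $R\Lambda$, such that $P(\bz)\le CR^d$ and $m^R_{\bz}\to\rho_0$. Since $\rho_0$ is bounded, an i.i.d.\ sample with density proportional to $\rho_0(\cdot/R)$ on the allowed region has these properties with positive probability. Put $\Phi^*=\kappa_{\bz}\otimes\Xi$. By \eqref{eq:smear}, \eqref{eq:P} and \eqref{eq:inside}, this sequence is admissible with profile $\rho_0$.

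Let $A$ be the event in the statement. For large $R$ it holds almost surely under $(\Phi^*)^2$, because the $\by$ particles avoid the core. The event is symmetric in the $N$ particles, so Proposition \ref{pr:cut}(i) gives $\PP(A)\ge cR^{-d}\int_A(\Psi^\circ)^2$. The conditional density of $\bx$ given $\by$ under $(\Psi^\circ)^2$ is
\[
g(\bx|\by)=Z(\by)^{-1}e^{-2U(\bx,\by)}\prod_{i\le n}\chi_1^2(x_i),
\]
where $Z(\by)$ is the normalization. Since $\chi_1(x_i)=1$ on the support of $\kappa_{\bz}$, Jensen's inequality gives
\[
\log\int_A(\Psi^\circ)^2\ge\big\langle\log(g/\kappa_{\bz}^2)\big\rangle_{\Phi^*}\ge-2\langle U\rangle_{\Phi^*}-\langle\log Z\rangle_\Xi-Cn .
\]
On the other hand, $g(\cdot|\by)$ is a probability density on $(R\Lambda)^n$ and $\chi_1\le1$, so
\[
-n\log|R\Lambda|\le\langle\log g\rangle_{\Psi^\circ}\le-2\langle U\rangle_{\Psi^\circ}-\langle\log Z\rangle_\Xi .
\]
Combining these bounds, we get
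\[
\log\PP(A)\ge-2\big(\langle U\rangle_{\Phi^*}-\langle U\rangle_{\Psi^\circ}\big)-CR^d\log R .
\]
It thus suffices to prove that
\begin{equation}\label{eq:goal}
\limsup R^{-d-1}\big|\langle U\rangle_{\Phi^*}-\langle U\rangle_{\Psi^\circ}\big|\le\cA(\rho,j).
\end{equation}

\emph{Step 2: A smooth flow.} Mollify $(\rho,j)$ in space and time on a small scale $\delta$, averaging only over later times. Take the convex combination of the result with $(\brho,0)$, giving the latter weight $\delta$, and call it $(\rho^\delta,j^\delta)$. This is a smooth path, and by convexity its action is at most $\cA(\rho,j)$. It satisfies
\[
\delta\brho\le\rho^\delta\le\|\rho\|_\infty,\qquad\rho^\delta_T=\brho,\qquad\W_2(\rho_0^\delta,\rho_0)\to0\ \text{ as }\delta\to0 .
\]
The velocity $u=j^\delta/\rho^\delta$ is smooth, with compact support in $[0,T)\times\Lambda$. Let $b$ be its spatial Lipschitz constant for the maximum norm on $\R^d$. Fix a small $\tau>0$ with $T/\tau\in\mathbb N$ and $\lambda:=1-(b+1)\tau\ge1/2$. Terms written as $O(\cdot)$ below may depend on $\delta$.

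\emph{Step 3: One time step.} Fix $t\in\{0,\tau,\dots,T-\tau\}$. Divide $\Lambda$ into $\lfloor R^{1/3}\rfloor^d$ equal cubes $Q_a$, with side $h$ and centers $c_a$. Choose integers $k_a$ with sum $n$ such that
\[
\Big|k_a-\frac n{\brho|\Lambda|}\int_{Q_a}\rho^\delta_t\Big|\le1 .
\]
Then $k_a/(hR)^d-\rho_t^\delta(c_a)\to0$ uniformly in $a$. For $s\in[0,\tau]$, the $a$th \emph{cell} is the cube of side $\lambda hR$ centered at $R(c_a+s\,u(t,c_a))$. Let $\phi_s$ be the product of the Dirichlet ground states of the cells, with $k_a$ particles in cell $a$, and let $\Phi_{t,s}=\phi_s\otimes\Xi$.

The centers of two cells are at distance at least $(1-b\tau)hR$ in the maximum norm. The cells are thus at distance at least $\tau hR$ from each other. Cells near the boundary of $R\Lambda$ do not move, so for small $\tau$ every cell stays at distance at least $\tau hR/2$ from that boundary. Since $hR$ is of order $R^{2/3}$, for large $R$ the cells lie in the inner cube and do not interact. By \eqref{eq:thermo},
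\[
R^{-d}\cH[\phi_s]=R^{-d}\sum_aD_{\lambda hR}(k_a)\to\int_\Lambda\lambda^de(\rho^\delta_t/\lambda^d)=\int_\Lambda e(\rho_t^\delta)+O(\tau).
\]
As $\rho_t^\delta$ has mass $\brho|\Lambda|$, the bound \eqref{eq:inside} gives, uniformly in $s$,
\begin{equation}\label{eq:cellenergy}
\limsup R^{-d}\cE[\Phi_{t,s}]\le\int F(\rho_t^\delta)+O(\tau).
\end{equation}
Moreover, $\Phi_{t,s}$ is admissible, and its profile is the image of $\rho_t^\delta$ under $x\mapsto x+s\,u(t,x)$. Because $\lambda\ge1/2$ and $\rho^\delta\le\|\rho\|_\infty$, its bound $K$ can be chosen independently of $t$, $s$, $\tau$ and $\delta$.

The state $\phi_s$ is the translate of $\phi_0$ by $sR\bm u$, where the constant vector $\bm u\in(\R^d)^n$ assigns $u(t,c_a)$ to each particle of cell $a$. We have $R^{-d}|\bm u|^2\to\int\rho^\delta_t|u(t,\cdot)|^2$. Since $\int\Phi_{t,s}\nabla_{\bx}\Phi_{t,s}=0$, the identity \eqref{eq:key} yields
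\begin{align*}
\Big|\frac d{ds}\langle U\rangle_{\Phi_{t,s}}\Big|
&=R\,\Big|\int\Phi_{t,s}\,\bm u\cdot\big(\nabla_{\bx}\Phi_{t,s}+\Phi_{t,s}\nabla_{\bx}U\big)\Big|\\
&\le R\,|\bm u|\,\cE[\Phi_{t,s}]^{1/2}\le R\Big(\frac{|\bm u|^2}4+\cE[\Phi_{t,s}]\Big).
\end{align*}
Integrating in $s$ and using \eqref{eq:cellenergy}, we obtain
\begin{equation}\label{eq:step}
\limsup R^{-d-1}\big|\langle U\rangle_{\Phi_{t,\tau}}-\langle U\rangle_{\Phi_{t,0}}\big|\le\tau\int\Big(\frac{|j_t^\delta|^2}{4\rho_t^\delta}+F(\rho_t^\delta)\Big)+O(\tau^2).
\end{equation}

\emph{Step 4: Summation.} Set $\Phi_{T,0}=\Psi^\circ$, whose profile is $\rho^\delta_T$. The density $\rho^\delta_{t+\tau}$ is the image of $\rho_t^\delta$ under the flow of $u$, and this flow differs from $x\mapsto x+\tau u(t,x)$ by $O(\tau^2)$. Lemma \ref{le:rearrange} therefore gives
\begin{align*}
\limsup R^{-d-1}\big|\langle U\rangle_{\Phi_{t,\tau}}-\langle U\rangle_{\Phi_{t+\tau,0}}\big|&=O(\tau^2),\\
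\limsup R^{-d-1}\big|\langle U\rangle_{\Phi^*}-\langle U\rangle_{\Phi_{0,0}}\big|&\le C\,\W_2(\rho_0,\rho_0^\delta),
\end{align*}
where $C$ does not depend on $\tau$ or $\delta$. Add these bounds to \eqref{eq:step}, summed over the $T/\tau$ time steps, and let $\tau\to0$. The left side of \eqref{eq:goal} is then at most $\cA(\rho^\delta,j^\delta)+C\W_2(\rho_0,\rho_0^\delta)$. Letting $\delta\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Proofs of Theorems \ref{th:LDP} and \ref{th:EFP}}\label{se:end}

\begin{proof}[Proof of Theorem \ref{th:LDP}]
The upper bound is Proposition \ref{pr:upper}. For the lower bound, let $m\in O$ with $J(m)<\infty$. Choose a large ball $B$ and a mollifier $\zeta$ with small support such that every measure that equals $m*\zeta$ on $B$ belongs to $O$. Lemma \ref{le:compact} and Proposition \ref{pr:lower}, with $\Gamma=\emptyset$, give
\[
\liminf R^{-d-1}\log\PP(m^R_{\bx}\in O)\ge-J(m).
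\]
Convexity, lower semicontinuity and the zero set of $J$ were obtained after Lemma \ref{le:dual}. The lower bound and exponential tightness imply that the level sets are compact \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:EFP}]
By translation invariance we may assume that $0\in\Omega$. The set $S=\{m:m(\Omega)=0\}$ is closed and does not contain $\brho$. Theorem \ref{th:LDP} thus gives the upper bound, and shows that the minimum of $J$ on $S$ is attained and positive.

To see that it is finite, choose $f\in C_c^\infty(\R^d)$ with $0\le f\le\brho$ and $f=\brho$ on $\Omega$. Let $f_1$ be a translate of $f$ along the first axis, with support disjoint from that of $f$. Integrating in the first coordinate gives a smooth compactly supported field $G$ with $\dv G=f_1-f$. For $t\le1$, set
\[
\rho_t=\brho+(1-t^2)\dv G,\qquad j_t=2tG,
\]
and continue with $(\brho,0)$. This path starts in $S$, and its action is finite because $\rho_t\ge t^2\brho$ for $t\le1$.

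For the lower bound, take an optimal path starting from a minimizer. For $\lambda>1$, the path $(\rho,j)(t/\lambda,x/\lambda)$ starts from a measure $m^\lambda$ with
\[
m^\lambda(\lambda\Omega)=0,\qquad J(m^\lambda)\le\lambda^{d+1}\mathfrak c(\Omega).
\]
By convexity, $\overline\Omega\subset\lambda\Omega$. Hence $m^\lambda*\zeta$ vanishes near $\overline\Omega$ when the support of $\zeta$ is small. Apply Lemma \ref{le:compact} with a ball that contains $\lambda\Omega$, and then Proposition \ref{pr:lower} with $O=\cM$ and $\Gamma=\overline\Omega$. Letting $\varepsilon\to0$ and $\lambda\to1$ proves the lower bound.

If $O$ is an open neighborhood of the set of minimizers, then $\inf_{S\setminus O}J>\mathfrak c(\Omega)$, because $J$ has compact level sets. The conditional statement follows from the upper bound for $S\setminus O$. Finally, suppose that $e$ is strictly convex. Optimal paths starting from two minimizers must have the same $\rho$ almost everywhere, since otherwise their average would have smaller action. By \eqref{eq:continuity}, with test functions concentrating at $t=0$, they start from the same measure.
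\end{proof}

\section{Examples}\label{se:examples}

\subsection{The Lieb--Liniger gas}

\begin{proposition}
If $d=1$ and $v=\gamma\delta_0$, then $e$ is smooth on $(0,\infty)$ with $e''>0$. Hence Theorems \ref{th:LDP} and \ref{th:EFP} hold for all $\gamma,\brho>0$, and the minimizer is unique.
\end{proposition}

\begin{proof}
This is the standard computation of the sound velocity \cite[Chapter I]{KBI}. By \eqref{eq:periodic} and Jensen's inequality, which do not use Assumption \ref{as:B}, $e$ is also the limiting energy density on the torus. That limit is given by the Bethe ansatz \cite{LL,DLP} as follows. Let $\mathcal K(k)=\gamma/(\gamma^2/4+k^2)$. For $q>0$, let $f_p$ solve
\[
2\pi f_p(k)-\int_{-q}^q\mathcal K(k-k')f_p(k')\,dk'=k^p,\qquad p\in\{0,2\}.
\]
Then $\rho=\int_{-q}^qf_0$ and $e(\rho)=\int_{-q}^qk^2f_0$.

The integral operator has norm less than $2\pi$. Thus $f_p$ is even and smooth in $(k,q)$, and $f_0\ge1/(2\pi)$. Differentiating in $q$ and using the symmetry of the kernel gives
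\[
\frac{d\rho}{dq}=4\pi f_0(q)^2,\qquad\frac{de}{dq}=4\pi f_0(q)f_2(q).
\]
So $q\mapsto\rho$ is a diffeomorphism of $(0,\infty)$, and $\mu=e'(\rho)=f_2(q)/f_0(q)$.

The function $\eta=f_2-\mu f_0$ vanishes at $\pm q$. This has two consequences. First, $d\mu/dq=\eta'(q)/f_0(q)$. Second, $\eta'$ solves the integral equation with right side $2k$. On odd functions, the operator acts on $[0,q]$ with the nonnegative kernel $\mathcal K(k-k')-\mathcal K(k+k')$. The Neumann series then gives $\eta'(q)>0$, and hence $e''>0$.
\end{proof}

\subsection{Smooth repulsive potentials}

\begin{proposition}
Suppose $v\in C^2(\R^d)$ satisfies Assumption \ref{as:A}(1). Then $e'$ exists and is locally Lipschitz on $(0,\infty)$. For almost every $\mu>0$, there is a unique $\brho$ with $e'(\brho)=\mu$, and Assumption \ref{as:B} holds at this density.
\end{proposition}

\begin{proof}
Let $\phi$ be the Dirichlet ground state of $n$ particles in a cube of side $r$, with $n/r^d\to a^{-d}$. Its dilation by a factor $\lambda$ has energy
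\[
\lambda^{-2}\|\nabla\phi\|^2+\sum_{i<k}\langle v(\lambda(x_i-x_k))\rangle_\phi .
\]
By \eqref{eq:P} and Lemma \ref{le:super}, the second derivative of this expression in $\lambda\in[1/2,2]$ is at most $Cn$, locally uniformly in $a$. Use $\lambda=1\pm s$ and pass to the limit. The energy per particle $\epsilon(a)=a^de(a^{-d})$ then satisfies
\[
\epsilon(a+as)+\epsilon(a-as)-2\epsilon(a)\le Cs^2,\qquad|s|\le1/2 .
\]
Thus $\epsilon$, and hence $e$, is locally semiconcave. Since $e$ is also convex, $e'$ is locally Lipschitz.

The bounds $c\rho^2-C\rho\le e(\rho)\le C\rho^2$ show that the range of $e'$ contains $(0,\infty)$. A locally Lipschitz function maps the set where its derivative vanishes or fails to exist onto a null set. For $\mu$ outside this null set, $e''(\brho)$ exists and is positive whenever $e'(\brho)=\mu$. This gives both uniqueness and Assumption \ref{as:B}.
\end{proof}

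\section{Conclusions and open problems}\label{se:conclusion}

For the gases considered here, the large deviations of the ground state are determined by the equation of state alone. The comparison of feedbacks reduces the problem to local energy estimates, so no information on condensation or on the excitation spectrum is needed.

Our assumptions leave out two natural cases. Hard cores are excluded, because the interpolation in Lemma \ref{le:rearrange} may bring particles too close together. Densities in a coexistence interval, on which $e$ is affine, are excluded as well. There the proof of Lemma \ref{le:LLN} breaks down, and one would expect the answer to depend on the phase that surrounds the origin.

The constant $\mathfrak c(\Omega)$ is identified as the value of a convex problem, and we have not evaluated it in closed form. Our proof also gives no information on lower order corrections. Finally, it uses the positivity of $\Psi$ throughout, so it does not apply to fermions in dimension $d\ge2$.

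\end{document}
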